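\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}

\title{Simplicity of the Lyapunov spectrum for hard ball systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lyapunov exponents of $N$ elastic hard balls on the standard $d$-dimensional torus with respect to Liouville measure. We show that every nonzero exponent is simple, for all $N,d\ge 2$ and all masses, provided that the configuration space has connected lift to Euclidean space. For $N=2$ this disproves Chernov's conjecture that the positive exponents of the periodic Lorentz gas are equal. The proof has two parts. We first show, with no bunching assumption, that a multiple exponent of a real analytic hyperbolic system forces an invariant real analytic subbundle of a tensor bundle. We then use grazing collisions to exclude such a subbundle. The main outside tools are Ledrappier's invariance principle and the connectivity by Hopf chains established in the proof of the Boltzmann--Sinai hypothesis.
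\end{abstract}
\maketitle

\section{Introduction}

Once a mechanical system is known to be hyperbolic, a basic question is whether its Lyapunov exponents are distinct. For products of independent random matrices they are, unless there is an algebraic obstruction \cite{GR,GM}. Similar criteria hold for locally constant or fiber bunched cocycles over hyperbolic systems \cite{BV,AV1,BPVL}. They do not apply to the derivative of a billiard in dimension three or more, whose distortion is unbounded near grazing collisions. In this paper we answer the question for the gas of hard balls.

Consider $N\ge2$ balls of radius $r$ and masses $m_1,\dots,m_N>0$ colliding elastically on $\R^d/\Z^d$, $d\ge 2$. As usual we fix the energy, set the total momentum to zero, and divide by translations. Let
\[
\mathcal V=\Big\{v\in(\R^d)^N:\ \sum m_iv_i=0\Big\},\qquad \langle v,w\rangle=\sum m_i\, v_i\cdot w_i,
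\]
put $n=\dim\mathcal V-1=d(N-1)-1$, and let
\[
\wt Q=\{q\in\mathcal V:\ |q_i-q_j-a|>2r\ \text{ for all } i\ne j,\ a\in\Z^d\}.
\]
The configuration space $Q$ is the quotient of $\wt Q$ by the lattice of those $q\in\mathcal V$ for which all $q_i-q_j$ lie in $\Z^d$. The hard ball flow is the billiard flow on $Q\times S^n$. Completing the program of Sinai and Chernov \cite{SC}, Sim\'anyi proved that this flow is hyperbolic and ergodic for Liouville measure whenever $Q$ is connected \cite{Si02,Si09,Si13}. It then has $n$ positive Lyapunov exponents $\la_1\ge\dots\ge\la_n$, their negatives, and one zero exponent.

\begin{thm}\label{main}
Let $N,d\ge2$, let the masses be arbitrary, and suppose that $\wt Q$ is nonempty and connected. Then
\[
\la_1>\la_2>\dots>\la_n>0 .
\]
\end{thm}

The hypothesis says that $Q$ is connected and that the balls can wind around the torus relative to one another. It holds for all sufficiently small $r$. There is no exceptional set of parameters, and in particular the masses may be equal.

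Simulations of hard disks show steps of apparently equal exponents near the bottom of the positive spectrum, which carry the so-called Lyapunov modes \cite{EFPZ}. For the systems in Theorem \ref{main} such a degeneracy is never exact. For $N=2$ the flow is the periodic Lorentz gas with scatterers of radius $2r$, and we obtain the following.

\begin{cor}\label{lorentz}
For every $d\ge3$ and $0<R<1/2$, the $d-1$ positive Lyapunov exponents of the Lorentz gas with spherical scatterers of radius $R$ centered on $\Z^d$ are distinct.
\end{cor}

Chernov conjectured that these exponents are all equal; see \cite{Ch}, and see \cite{AS1}, where the conjecture is recorded as open. For the dilute random Lorentz gas in dimension three, kinetic theory predicts distinct exponents \cite{LBD}. The closest rigorous results that we know are those of Al Dowais and Stoyanov \cite{AS1,AS2}. They separate the two positive exponents of certain open billiards in $\R^3$ whose trapped orbits lie in a plane, so that the cocycle splits. We know of no earlier proof that two positive exponents of a hard ball system differ for Liouville measure.

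The first half of the proof is a general statement. The terms in it are defined in Section \ref{back}.

\begin{thm}\label{hull}
Let $(X,f,\mu)$ be an analytic hyperbolic system, $\E$ a tensor bundle over $X$, and $\E^{\rm top}$ the Oseledets subbundle of its largest exponent. For every measurable invariant subbundle $\sigma\subset\E^{\rm top}$ there is an almost analytic invariant subbundle $Z\subset\E$ with $Z\cap\E^{\rm top}=\sigma$.
\end{thm}

A multiple exponent gives a proper subbundle $\sigma$ for a suitable $\E$. In the second half of the proof we show that, for hard balls, the fibers of $Z$ must be invariant under the whole symplectic group. This is a contradiction. The argument gives no lower bound on the gaps, which leaves the following problem.

\textbf{Question}: How small is $\min_i(\la_i-\la_{i+1})$ when $N$ is large?

The passage from equal exponents to a structure that is regular along leaves rests on the invariance principle of Ledrappier \cite{Le}; see also \cite{AV2}. For fiber bunched cocycles Kalinin and Sadovskaya \cite{KaS} combined it with amenable reduction to obtain continuous invariant structures, and Butler \cite{Bu} used such structures to prove rigidity for geodesic flows. Without bunching the structure is regular along only one family of leaves, and our main task is to enlarge it to one that is regular along both. To obtain analyticity in all variables we combine de la Llave's version \cite{dlL} of Journ\'e's lemma \cite{J} with an argument in the style of the cross theorems of Hartogs and Siciak \cite{Sic}. Near grazing we write the collision as the time one map of a singular Hamiltonian, as Marvizi and Melrose do for convex billiards \cite{MM}.

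Section \ref{back} collects the results that we quote. Section \ref{leaf} treats subbundles that are analytic along leaves. Theorem \ref{hull} is proved in Section \ref{pfhull} and Theorem \ref{main} in Section \ref{pfmain}. The letters $C$ and $c$ denote positive constants whose values may change from line to line.

\section{Background on Analytic Hyperbolic Systems}\label{back}

\subsection{Pesin theory}

\begin{defn}\label{ahs}
Let $X$ be a relatively compact open set in a real analytic Riemannian $2n$-manifold, $\mu$ a probability measure on $X$ with smooth positive density, and $f$ an invertible ergodic transformation of $(X,\mu)$. We call $(X,f,\mu)$ an \emph{analytic hyperbolic system} if the following hold.
\begin{enumerate}
\item There is $\delta:X\to(0,1]$ with $\log\delta\in L^1(\mu)$ such that, for a.e.\ $z$, the ball of radius $\delta(z)$ about $z$ lies in $X$, and $f^{\pm1}$ extend holomorphically from it to the complex ball of the same radius, with derivative at most $1/\delta(z)$.
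\item There are $n$ positive and $n$ negative Lyapunov exponents.
\end{enumerate}
\end{defn}

From now on $\E$ is a tensor bundle or a bundle of jets of sections of one, and $f_*$ is the induced action. Invariant subbundles are measurable and defined modulo null sets. Let $\B$ be the unit ball of $\C^n$. We use the following standard facts \cite{KS,BP}. The graph transform is carried out over $\C$, with the usual estimates.

\smallskip
(P1) \emph{Charts.} There are tempered holomorphic Lyapunov charts. The chart at $z$ contains complex unstable and stable discs $D^u(z)$ and $D^s(z)$, each identified with $\B$, whose real parts are the local manifolds $W^u_{\rm loc}(z)$ and $W^s_{\rm loc}(z)$. For some $\kappa<1$,
\[
f^{-1}D^u(fz)\subset\kappa D^u(z),\qquad fD^s(z)\subset\kappa D^s(fz).
\]
The charts trivialize $\E$. On the chart at $z$, the matrix of $f_*$ and its inverse have norm at most $e^{\ell(z)}$, with $\ell$ integrable. The global leaves $W^u(z)$ and $W^s(z)$ are obtained by iterating the local ones wherever the iterates are nonsingular.

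\smallskip
(P2) \emph{Absolute continuity.} Both laminations are absolutely continuous. We call a point \emph{typical} if it lies in a suitable invariant set of full measure. We may assume that almost every point on either leaf of a typical point is typical. For every $c>0$ there is $c'>0$ such that, if $\mu(A)\ge c$, then the points $z\in A$ with $\operatorname{Leb}(A\cap W^u_{\rm loc}(z))\ge c'$ have measure at least $c/2$.

\smallskip
(P3) \emph{Blocks.} Every set of positive measure contains a compact set $\Lambda$ of positive measure, called a \emph{block}, with the following properties. Real analytic coordinates $(x,y)$ identify a complex neighborhood of $\Lambda$, which can be taken as small as we wish, with $3\B\times3\B$, and $\Lambda\subset\frac1{10}(\B\times\B)$. A \emph{horizontal disc} is the graph of a holomorphic map $g:2\B\to\frac12\B$ with $\|Dg\|\le\frac1{10}$, and \emph{vertical discs} are defined symmetrically. Through each $z\in\Lambda$ pass a horizontal disc $H(z)\subset D^u(z)$ and a vertical disc $V(z)\subset D^s(z)$. These discs and the charts are continuous on $\Lambda$.

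If $k$ is large and both $z$ and $z^-=f^{-k}z$ lie in $\Lambda$, then $f^k$ continues to a biholomorphism $G$ between open subsets of $2\B\times2\B$ containing $V(z^-)$ and $H(z)$ respectively. It equals $f^k$ at real points. The image under $G$ of a horizontal disc is a horizontal disc within $C\kappa^k$ of $H(z)$, which $G^{-1}$ contracts by $C\kappa^k$. The symmetric statement holds for $G^{-1}$ and vertical discs. For some $C_0$, the maps $G^{\pm1}$ extend to the $e^{-C_0k}$-neighborhoods of their domains and act there on $TX$ and $\E$ with norm at most $e^{C_0k}$. Forward and backward Birkhoff sums of $\ell$ of length $k$ starting in $\Lambda$ are at most $C_0k$. A compact subset of $\Lambda$ of positive measure is a block with the same constants.

\smallskip
(P4) \emph{Partitions} \cite{LS,KS}. Given a block $\Lambda$ and $\e>0$, there is a set $S$ of positive measure which is a disjoint union of open pieces of discs $\e W^u_{\rm loc}(z)$, $z\in\Lambda$, and a measurable partition $\xi$ of $S$ into subsets of these pieces, with the following properties. If $T$ is the first return map to $S$, then $T^{-k}\xi$ increases to the partition into points. For a.e.\ $z$ the atom $\xi(z)$ contains almost every point of a neighborhood of $z$ in $W^u(z)$.

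\begin{defn}\label{aa}
An invariant subbundle $Z\subset\E$ is \emph{almost analytic} if at a.e.\ $z$ there is a germ $\wh Z_z$ of a real analytic subbundle of $\E$, depending equivariantly on $z$, such that
\begin{enumerate}
\item $\wh Z_z(z)=Z(z)$, and $z$ is a density point of the set of $p$ for which $\wh Z_p$ is the germ of $\wh Z_z$ at $p$;
\item $\wh Z_z$ continues analytically along $W^u(z)$ and $W^s(z)$, and its continuation to a typical point $p$ of either leaf is $\wh Z_p$.
\end{enumerate}
\end{defn}

\subsection{Regularity tools}
Sections over discs carry the supremum norm.

\begin{lem}\label{findim}
For every $a>0$ there are finite dimensional spaces $F_z$ of bounded holomorphic sections of $\E$ over $D^u(z)$, and constants $C(z)$, both measurable in $z$, such that
\[
\operatorname{dist}(f^j_*s,F_z)\le C(z)e^{-aj}\|s\|
\]
for all $j\ge0$ and all bounded holomorphic sections $s$ over $D^u(f^{-j}z)$.
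\end{lem}

\begin{proof}
By (P1), $f_*$ maps square integrable holomorphic sections over $D^u(z)$ to bounded ones over $D^u(fz)$, with norm at most $Ce^{\ell(z)}$. As an operator between Bergman spaces it is compact and injective. The multiplicative ergodic theorem for such cocycles \cite{LL} splits the Bergman space into a finite dimensional invariant space $F_z$ and an invariant complement with growth rate less than $-a$. The projections are tempered, and the estimate follows.
\end{proof}

\begin{thm}[Ledrappier \cite{Le}]\label{led}
Let $T$ be an ergodic automorphism of a Lebesgue space and $\xi$ a measurable partition such that $T^{-k}\xi$ increases to the partition into points. Let $A$ generate a linear cocycle over $T^{-1}$. Suppose that $A$ is constant on the atoms of $\xi$, that $\log\|A^{\pm1}\|$ are integrable, and that all Lyapunov exponents are equal. Then every invariant measurable family of probability measures on projective space is essentially constant on almost every atom of $\xi$.
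\end{thm}

\begin{thm}[de la Llave {\cite[Theorem 5.7]{dlL}}]\label{llave}
Let $\zeta$ be a function on the union of the real parts of the discs $H(z)$ and $V(z)$, $z\in\Lambda$, of a block. If $\zeta$ is uniformly $C^\infty$ along these discs, then for every $K$ it agrees with a $C^K$ function on a subset of $\Lambda$ of positive measure.
\end{thm}

We will twice use the fact that a plurisubharmonic function is nearly maximal, on a small scale, at most real points.

\begin{lem}\label{psh}
For all $\e,\eta>0$ there is $\delta>0$ with the following property. If $v\not\equiv-\infty$ is plurisubharmonic and bounded above on $\B$, then
\[
\sup_{x+\delta\B}v-v(x)\le\e\Big(\sup_{\B}v-\sup_{\frac12\B}v\Big)
\]
for all real $x\in\frac12\B$ outside a set of Lebesgue measure at most $\eta$.
\end{lem}

\begin{proof}
We may assume that $\sup_\B v=0$ and $\sup_{\frac12\B}v=-1$. Suppose that $v\le-t$ on a real subset of $\frac12\B$ of measure $\eta$. The two constants theorem on complexified real lines gives $v\le-c(\eta)t$, first on the real points of $\frac34\B$ and then on all of $\frac12\B$. Hence, for some $t=t(\eta)$, we have $v\ge-t$ on the real points of $\frac12\B$ outside a set of measure $\eta$.

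Cover these real points, with bounded overlap, by balls $x_j+\delta\B$. Let $a_j$ and $b_j$ be the suprema of $v$ on $x_j+2\delta\B$ and $x_j+4\delta\B$. The first paragraph, rescaled, gives $v\ge b_j-t(b_j-a_j)$ on the real points of $x_j+\delta\B$ outside a set of measure $(4\delta)^n\eta$. The supremum over a ball is convex in the logarithm of the radius, so $b_j-a_j\le |a_j|\log2/\log(1/4\delta)$. If $x\in x_j+\delta\B$ avoids all the exceptional sets, then $|a_j|\le t$, and the left side in the lemma is at most $t^2\log 2/\log(1/4\delta)$. The exceptional sets have total measure at most $C\eta$, and $\eta$ was arbitrary.
\end{proof}

\subsection{Hard balls}
Suppose that $Q$ is connected. Let $X$ be the set of outgoing nontangential unit vectors at the smooth points of $\partial Q$, let $f$ be the collision map, and let $\mu$ be its smooth invariant measure. This is an analytic hyperbolic system. Ergodicity and hyperbolicity were recalled above. The map $f$ is found by solving a quadratic equation. So we can take for $\delta$ a constant times a power of the product of the distance to the singular set, the normal velocities at the neighboring collisions, and $(1+\tau)^{-1}$, where $\tau$ is the sum of the two adjacent flight times. The logarithms of these quantities are integrable. Indeed $\tau$ is integrable, and on $\{\tau\le t\}$ the singular set lies in $O(t^C)$ algebraic hypersurfaces of bounded degree, each with an $\e$-neighborhood of measure $O(\e)$. The exponents of $f$ are proportional to the nonzero exponents of the flow.

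There are finitely many hyperplanes in $\R^d$ such that a line parallel to none of them passes at distance less than $2r$ from every point of the torus. Let $\Omega_0\subset S^n$ be the set of $v$ for which all $v_i-v_j$ are nonzero and at least one lies outside these hyperplanes. No orbit starting with velocity in $\Omega_0$ is collision free. For $N\ge3$ the complement of $\Omega_0$ has codimension at least two, so $\Omega_0$ is connected.

Call a measurable subset $A$ of an open set $U\subset\wt Q\times S^n$ \emph{saturated} if any two typical points that are joined inside $U$ by an arc of a stable manifold, an unstable manifold or a flow line lie both in $A$ or both outside $A$.

\begin{thm}[\cite{SC,KSS,BCST,Si09,Si13}]\label{hopf}
If $U\subset\wt Q\times\Omega_0$ is open and connected, then every saturated subset of $U$ has zero or full measure in $U$.
\end{thm}

These papers state their conclusions for ergodic components, so we indicate where this form is proved. The zig-zag theorem \cite{SC,KSS,BCST} joins almost all points near a sufficient phase point with at most one singularity by Hopf chains inside a small neighborhood. Its hypothesis, the Chernov--Sinai Ansatz, is verified in \cite{Si13}. By \cite[\S4]{Si09}, the remaining points lie on countably many hypersurfaces, apart from a slim set, that is, a subset of a countable union of closed null sets of codimension two. By \cite[Main Lemma 3.5 and \S4]{Si09}, no open piece of such a hypersurface consists of nonsufficient points. The remaining points therefore form a slim set, which does not disconnect $U$.

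\section{Subbundles Analytic along Leaves}\label{leaf}

An invariant subbundle $\sigma\subset\E$ is \emph{$u$-analytic} if, for a.e.\ $z$, it agrees almost everywhere on $W^u(z)$ with an analytic subbundle $\sigma_z$ along that leaf which extends holomorphically to $D^u(z)$. We then have $\sigma(p)=\sigma_z(p)$ at all typical $p\in W^u(z)$. Applying the definition to $f^{-1}$ gives the notion of an \emph{$s$-analytic} subbundle. Each result of this section also applies to $f^{-1}$.

\begin{lem}\label{upgrade}
Let $\sigma$ be invariant. Suppose that for a positive measure set of $z$ there is a germ $\sigma_z$ of an analytic subbundle along $W^u(z)$ such that $z$ is a density point of $\{\sigma=\sigma_z\}$ in the leaf. Then $\sigma$ is $u$-analytic.
\end{lem}

\begin{proof}
The germ is unique, so it is equivariant, and by ergodicity it exists almost everywhere. The backward orbit of $z$ returns to a set on which the germs have a definite radius of convergence. Pushing forward from these times extends $\sigma_z$ to $D^u(z)$ and $W^u(z)$.

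Take $\xi$ and $T$ from (P4). Almost every atom is divided, according to the bundle $\sigma_z$, into countably many classes of positive measure. Let $p(z)$ be the conditional measure of the class of $z$ in $\xi(z)$. Its conditional measure in $(T^{-k}\xi)(z)$ is $p(T^kz)$, and this tends to $1$ by the martingale theorem. Hence $p=1$ almost everywhere. So $\sigma=\sigma_z$ almost everywhere near $z$ in the leaf, and by recurrence on the whole leaf.
\end{proof}

\begin{lem}\label{top}
Every invariant subbundle $\sigma\subset\E^{\rm top}$ is $u$-analytic.
\end{lem}

\begin{proof}
Let $\la$ be the top exponent. For $v\in\E^{\rm top}(z)$ and $p\in D^u(z)$, move $f_*^{-k}v$ to the fiber over $f^{-k}p$ by the chart trivialization and then apply $f_*^k$. At time $-k$ the cocycles along the orbits of $p$ and $z$ differ by $O(\kappa^ke^{\e k})$ for every $\e>0$. Comparing them in a Lyapunov norm shows that the cocycle along the orbit of $p$, from time $-k$ to time $-i$, has norm $O(e^{\la(k-i)+\e k})$. Consecutive terms of our sequence therefore differ by $O(\kappa^ke^{3\e k})$. So it converges to a bounded holomorphic section $s_v$ with $s_v(z)=v$.

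The same estimate shows that, for some $\theta>0$,
\[
|f_*^{-i}s_v(p)-f_*^{-i}v|=O(e^{-(\la+\theta)i}).
\]
This property determines $s_v(p)$, is transitive, and does not depend on the choice of tempered charts. Thus at typical points $p$ the sections $s_v$ span $\E^{\rm top}(p)$, and the construction based at $p$ gives the same sections. Call them \emph{parallel}. The map $f_*$ preserves parallel sections.

Choose $\Lambda$ and $\e$ in (P4) so that the norm of a parallel section varies by at most a factor $2$ on each piece of $S$. Choose measurably a uniformly bounded and uniformly independent basis of parallel sections on each piece. In these bases the cocycle induced on $\E^{\rm top}$ over $T^{-1}$ is constant on the atoms of $\xi$. It is integrable and has one exponent, and the same is true of its $l$-th exterior power, where $l$ is the rank of $\sigma$. Apply Theorem \ref{led} to the Dirac masses at $\bigwedge^l\sigma$. We find that $\sigma$ is spanned by parallel sections on almost every atom, and Lemma \ref{upgrade} applies.
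\end{proof}

The next lemma shows that approximation to one fixed order is enough for analyticity.

\begin{lem}\label{crit}
There is $K$, depending only on the system and on $\E$, with the following property. Let $\sigma\subset\E$ be invariant of rank $l$, and let $c>0$. Suppose that for arbitrarily small $\rho$ there is a set $A$ with $\mu(A)\ge c$ such that, for each $z\in A$, some holomorphic section $s$ of $\bigwedge^l\E$ over $\rho D^u(z)$ satisfies $1\le|s|\le2$ and
\[
\angle\big(s(p),\textstyle\bigwedge^l\sigma(p)\big)\le\rho^K\qquad\text{for all }p\in A\cap\rho D^u(z).
\]
Then $\sigma$ is $u$-analytic.
\end{lem}

\begin{proof}
Let $\ell$ be as in (P1) for all exterior powers of $\E$. Fix $L>\int\ell\,d\mu$ and $K>4L/|\log\kappa|$. Take $F_z$ from Lemma \ref{findim} for $\bigwedge^l\E$, with $a=5L$. Given $\rho$, let $k$ be the least integer with $\kappa^k\le\rho$. Let $A'$ be the set of $z'\in f^{2k}A$ such that
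\[
\sum_{i=1}^{2k}\ell(f^{-i}z')\le2Lk,\qquad \operatorname{Leb}\big(f^{2k}A\cap W^u_{\rm loc}(z')\big)\ge c'.
\]
By (P2) and the ergodic theorem, $\mu(A')\ge c/4$ for small $\rho$. So a positive measure set of points $z'$ lies in $A'$ along some sequence $\rho\to0$.

Fix such a $z'$, and let $s$ be the section given at $f^{-2k}z'$. Then $f^k_*s$ is defined on all of $D^u(f^{-k}z')$ and has norm at most $2e^{2Lk}$. Hence $f_*^{2k}s$ is within $2C(z')e^{-3Lk}$ of $F_{z'}$. On the other hand $|f_*^{2k}s|\ge e^{-2Lk}$ everywhere on $D^u(z')$. Its angle with $\bigwedge^l\sigma$ on $f^{2k}A$ is at most $C\rho^Ke^{4Lk}$, which tends to $0$.

We obtain sections of norm one in $F_{z'}$ whose angles with $\bigwedge^l\sigma$ tend to $0$ uniformly on subsets of $W^u_{\rm loc}(z')$ of measure at least $c'$. Since $F_{z'}$ is finite dimensional, a subsequence converges. The limit is a nonzero holomorphic section that lies in $\bigwedge^l\sigma$ on a set of positive measure in the leaf. At almost every point of that set it provides the germ required by Lemma \ref{upgrade}.
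\end{proof}

We come to the main step, which takes the place of fiber bunching.

\begin{prop}\label{twosided}
Let $\sigma\subset\E$ be $u$-analytic. There is a smallest $s$-analytic subbundle $Z$ containing $\sigma$, and $Z$ is $u$-analytic.
\end{prop}

\begin{proof}
Consider the germs $Y$ of analytic subbundles along $W^s(z)$ for which $z$ is a density point of $\{\sigma\subset Y\}$. Their least rank is invariant, so it equals a constant $l$ almost everywhere. At a typical $z$ there is only one such germ $Z_z$ of rank $l$. Otherwise the intersection of two of them would give a smaller rank on a positive measure subset of the leaf. Put $Z(z)=Z_z(z)$. By uniqueness, $Z_p=Z_z$ at typical density points $p$ of $\{\sigma\subset Z_z\}$. Hence $\sigma\subset Z$, and $Z$ is $s$-analytic by Lemma \ref{upgrade}. Minimality of $l$ also gives:
\begin{itemize}
\item[$(*)$] If $z$ is typical and a holomorphic section of $\E^*$ over $D^s(z)$ annihilates $\sigma$ on a set of positive measure in $W^s_{\rm loc}(z)$, then it annihilates $Z_z$.
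\end{itemize}
Thus $Z$ is the smallest $s$-analytic subbundle containing $\sigma$. We may assume $0\ne Z\ne\E$, and we verify the hypothesis of Lemma \ref{crit} for $Z$.

\smallskip
\emph{Step 1: finitely many unstable leaves detect $Z$.}
Fix a block $\Lambda$ of typical points, small enough that $\sigma$ and $Z$ are graphs of bounded holomorphic matrix functions along its horizontal and vertical discs respectively. Apply Lemma \ref{findim} to $f^{-1}$ and $\E^*$ with $a=4C_0+4$. This gives spaces $F_z$ of sections over $D^s(z)$. By Lusin's theorem we may assume that $C(z)$ is bounded on $\Lambda$, and that $Z_z$, $F_z$ and the subspace of $F_z$ annihilating $Z_z$ vary continuously on $\Lambda$.

Choose $z_*$ in the support of $\mu|\Lambda$ such that $\Lambda\cap V(z_*)$ has positive leaf measure. By $(*)$ there are distinct points $p_1,\dots,p_m\in\Lambda\cap V(z_*)$ and nonzero vectors $e_i\in\sigma(p_i)$ such that any $\varphi\in F_{z_*}$ that annihilates all $e_i$ annihilates $Z_{z_*}$. Extend $e_i$ to a holomorphic section of $\sigma$ over $H_i=H(p_i)$, with norm bounded above and below. Now shrink $\Lambda$ to a neighborhood of $z_*$, keeping the discs $H_i$. By continuity,
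\begin{equation}\label{detect}
\big\|\varphi(z)|_{Z(z)}\big\|\le C\max_i\big|\varphi(e_i)\big(H_i\cap V(z)\big)\big|\qquad(z\in\Lambda,\ \varphi\in F_z).
\end{equation}
By (P2) we may assume that the points $H_i\cap V(z)$ are typical. Then $e_i$ lies in $Z_z$ at these points.

For some $c>0$ and infinitely many $k$, the set $\Lambda_k=\Lambda\cap f^k\Lambda$ has measure at least $2c$. Fix a large such $k$; constants will not depend on it. For each horizontal disc $H=\{y=g(x)\}$ through a point of $\Lambda_k$, take the map $G$ that (P3) associates with one such point. Then $G$ maps $V(f^{-k}z)$ into $V(z)$ for every $z\in H\cap\Lambda_k$. Write
\[
G(H_i)=\{y=g(x)+\gamma_i(x)\},\qquad |\gamma_i|\le C\kappa^k,
\]
and let $e_i'(x)$ be the section $G_*e_i$ over this disc. We have $e^{-Ck}\le|e'_i|\le e^{Ck}$. The real parts of the $H_i$ are disjoint, so the bounds on $G^{-1}$ give $|\gamma_i(x)-\gamma_j(x)|\ge e^{-Ck}$ for $i\ne j$ and real $x\in\B$.

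\smallskip
\emph{Step 2: bounded interpolation on a wide box.}
Fix $\e>0$ with $\e K<1$ and $\kappa<e^{-6\e}$, where $K$ is from Lemma \ref{crit}. Put
\[
w=e^{-2\e k},\qquad w'=e^{-3\e k},\qquad \mathsf y=(y-g(x))/w'.
\]
Let $\W$ be the Banach space of power series in $\mathsf y$ with values in the fiber of $\E^*$, with the $\ell^1$ norm in the monomial basis. For $x\in\B$ define
\[
M(x):\W\to\C^m,\qquad M(x)\varphi=\big(\varphi(\gamma_i(x)/w')\cdot e_i'(x)\big)_{i=1}^m .
\]
Let $\Delta(x)$ be the supremum of the absolute values of the $m\times m$ minors of $M(x)$ in the monomial basis. Then $\log\Delta$ is plurisubharmonic and at most $Ck$. At real $x$, Lagrange interpolation gives a right inverse of $M(x)$ of norm at most $e^{Ck}$, so $\log\Delta(x)\ge-Ck$.

By Lemma \ref{psh} and absolute continuity there are $\delta>0$, independent of $k$, and a set $A\subset\Lambda_k$ with $\mu(A)\ge c$, such that
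\[
\sup_{x_0+\delta\B}\Delta\le e^{\e k}\Delta(x_0)\qquad\text{whenever } z=(x_0,g(x_0))\in A .
\]
Fix such a $z$, put $\mathsf x=(x-x_0)/w$, and regard $M$ and $e_i'$ as functions of $\mathsf x$. By Cauchy's estimate, every minor varies by $O(e^{-\e k})\Delta(x_0)$ on $|\mathsf x|<1$. Choose $m$ monomials whose minor at $\mathsf x=0$ has absolute value at least $\Delta(x_0)/2$, and let $\W_0$ be their span. By Cramer's rule, the projection $\Pi(\mathsf x)$ of $\W$ onto $\W_0$ along $\ker M(\mathsf x)$ is holomorphic on $|\mathsf x|<1$, and $\|\Pi(\mathsf x)\|\le C$.

\smallskip
\emph{Step 3: extension from the stable leaf.}
The disc $V(z)$ is a graph $\mathsf x=h(\mathsf y)$, and the $\ell^1$ norm of $h$ is $O(w'/w)=o(1)$. Let $(\mathsf x_i,\mathsf y_i)$ be its intersection with $G(H_i)$. Define
\[
\ev\varphi=\big(\varphi(\mathsf y_i)\cdot e_i'(\mathsf x_i)\big)_{i=1}^m,\qquad (P\varphi)(\mathsf y)=\big(\Pi(h(\mathsf y))\varphi\big)(\mathsf y).
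\]
Since $M\Pi=M$, we have $\ev\circ P=\ev$. Expanding $\Pi$ in powers of $\mathsf x$ gives $P=\Pi(0)+E$, where $E$ is an operator on $\W$ of norm $o(1)$. Therefore
\begin{equation}\label{neumann}
\ev=\ev\circ\,\Pi(0)\,(1-E)^{-1}.
\end{equation}
The points $\mathsf y_i$ are distinct, so $\ev$ is onto. By \eqref{neumann} its restriction to $\W_0$ is onto. As $\dim\W_0=m$, this restriction is injective.

Let $\alpha$ be a unit covector annihilating $Z(z)$. Extend it to a uniformly bounded holomorphic section $\varphi$ over $V(z)$ annihilating $Z_z$. Then $\|\varphi\|_\W\le C$ and $\ev\varphi=0$. By \eqref{neumann}, $\varphi'=(1-E)^{-1}\varphi$ satisfies $\Pi(0)\varphi'=0$. Put
\[
\Phi(\mathsf x,\cdot)=(1-\Pi(\mathsf x))\varphi'.
\]
This is a holomorphic section of $\E^*$ on the box $|\mathsf x|,|\mathsf y|<1$. It is bounded by $C$, it annihilates $e_i'$ along $G(H_i)$ for every $i$, and $\Phi(z)=\varphi'(0)=\alpha+o(1)$.

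\smallskip
\emph{Step 4: the extension almost annihilates $Z$.}
Let $z'\in H\cap\Lambda_k$ have $|\mathsf x|<1/2$, and put $z^-=f^{-k}z'$. The section $\Phi$ is defined on the part of $D^s(z')$ of radius $w'/C$. Since $\kappa^{k/2}=o(w')$, its pullback by $\lfloor k/2\rfloor$ iterates is defined on a whole stable disc, where its norm is at most $Ce^{C_0k}$. By the choice of $a$, the pullback $(f^k)^*\Phi$ is within $Ce^{-(C_0+2)k}$ of $F_{z^-}$. This pullback annihilates $e_i$ at $H_i\cap V(z^-)$. Applying \eqref{detect} at $z^-$ and pushing forward again, we get
\[
\big\|\Phi(z')|_{Z(z')}\big\|\le Ce^{-2k}.
\]

Let $\alpha$ run through an orthonormal basis of the annihilator of $Z(z)$. Take $\rho=w/C$ with $C$ large. On $\rho D^u(z)$ the resulting sections $\Phi$ stay close to this basis. Their exterior product, after dualizing and scaling, is a section $s$ of $\bigwedge^l\E$ with $1\le|s|\le2$. Its angle with $\bigwedge^lZ$ on $A\cap\rho D^u(z)$ is at most $Ce^{-2k}\le\rho^K$. Lemma \ref{crit} now shows that $Z$ is $u$-analytic.
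\end{proof}

\section{Proof of Theorem \ref{hull}}\label{pfhull}

\begin{prop}\label{cross}
An invariant subbundle $Z$ of a tensor bundle that is both $u$-analytic and $s$-analytic is almost analytic.
\end{prop}

\begin{proof}
\emph{Step 1: formal germs.}
Take a small block $\Lambda$, equal to the support of $\mu|\Lambda$, on which the extensions of $Z$ to the discs $H(z)$ and $V(z)$ vary continuously. We may assume that they are graphs of a matrix function $\zeta$ with $\|\zeta\|\le1$. The horizontal and vertical extensions agree at almost every intersection point, and hence at all of them.

By Theorem \ref{llave}, for each $K$ the function $\zeta$ agrees with a $C^K$ function on a set of positive measure. At a density point of that set, the $K$-jet of this function is determined by $Z$. By ergodicity, almost every $z$ therefore carries a formal germ $\wh Z_z$ of a subbundle, and these germs are equivariant. Write $\zeta_\alpha(z)$ for the Taylor coefficients of $\wh Z_z$.

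The $j$-jets of sections of $\wh Z_z$ form an invariant subbundle $Z_j$ of the bundle of $j$-jets of sections of $\E$. For every $K$ it agrees with a $C^K$ subbundle on a set of positive measure. Taylor polynomials along leaves then verify the hypothesis of Lemma \ref{crit}, so $Z_j$ is $u$-analytic and $s$-analytic. Near $z$ on either complex disc, $Z_j$ consists of the jets of sections of a subbundle, by analytic continuation. By recurrence this holds on the whole disc. Consequently all $\zeta_\alpha$ extend holomorphically to $H(z)$ and $V(z)$.

Along these discs we have
\begin{equation}\label{holonomic}
d\zeta_\alpha=\sum_i(\alpha_i+1)\,\zeta_{\alpha+\mathbf e_i}\,dp_i,
\end{equation}
where $p_1,\dots,p_{2n}$ are the coordinates. Indeed, this holds at leafwise density points of the sets where $\zeta$ agrees with a smooth function. It is an analytic and invariant condition, so it holds on almost every disc.

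To measure the growth of the coefficients, put
\[
\omega_j=\max\Big(0,\ \max_{1\le|\alpha|\le j}\frac{\log\|\zeta_\alpha\|}{|\alpha|}\Big).
\]
This function is continuous and plurisubharmonic on each disc. In the next two steps we write $\omega=\omega_j$, and all constants are independent of $j$.

\smallskip
\emph{Step 2: the oscillation of $\omega$.}
On a ball of radius $\rho\le ce^{-\omega(p)}$, the $j$-th Taylor polynomial of $\zeta$ at $p$ stays within $C\rho e^{\omega(p)}$ of $\zeta(p)$. Transform its graph by a map $G$ as in (P3), or by $G^{-1}$, and apply Cauchy's estimates. This gives
\begin{equation}\label{quasi}
|\omega(Gp)-\omega(p)|\le Ck\qquad\text{for }p\in G^{-1}H(z).
\end{equation}
For $z\in\Lambda$ let $o(z)$ be the supremum of $\omega-\omega(z)$ over the part of $H(z)$ above $\B$. Normalize $\mu|\Lambda$ to a probability measure. By Lemma \ref{psh} and absolute continuity there are $\delta>0$, independent of $j$, and a set $\Lambda'\subset\Lambda$ of measure at least $9/10$, such that for $z\in\Lambda'$ we have $\omega-\omega(z)\le o(z)/2$ on the $\delta$-neighborhood of $z$ in $H(z)$.

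Let $T(z)=f^{k(z)}z$ be a fixed high iterate of the first return map to $\Lambda$, so that $G^{-1}H(Tz)$ lies in that neighborhood. The function $k(z)$ is integrable. By \eqref{quasi},
\[
o(Tz)\le o(z)+Ck(z)\ \text{ on }\Lambda,\qquad o(Tz)\le\tfrac12o(z)+Ck(z)\ \text{ on }\Lambda'.
\]
For $t>0$ let $\beta=\log\max(o,t)$. These inequalities give
\[
\beta\circ T-\beta\le\log(1+Ck/t)-(\log2)\,1_{\Lambda'\cap\{o\ge2t\}}.
\]
A measurable coboundary whose positive part is integrable has integral zero. So we can choose $t$, independently of $j$, such that $\Lambda'\cap\{o\ge2t\}$ has measure at most $1/10$. The same argument applies to vertical discs. Thus, for $z$ in a set of measure at least $3/5$,
\begin{equation}\label{osc}
\omega\le\omega(z)+2t\quad\text{on the parts of $H(z)$ and $V(z)$ above $\B$}.
\end{equation}

\smallskip
\emph{Step 3: convergence.}
Let $z$ satisfy \eqref{osc}, and write $H(z)=\{y=g(x)\}$ and $V(z)=\{x=h(y)\}$. Use the coordinates $x'=x-h(y)$, $y'=y-g(x)$ on a ball of fixed size. As in \eqref{quasi}, this changes $\omega$ by at most $C$. Let $c_{\alpha\beta}$ be the coefficient of $x'^\alpha y'^\beta$ in $\wh Z_z$, where $1\le|\alpha|+|\beta|\le j$.

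By \eqref{holonomic}, $c_{\alpha\beta}$ is the $\alpha$-th Taylor coefficient of the holomorphic function $\zeta_{0\beta}$ on $\{y'=0\}$. By \eqref{osc} and Cauchy's estimate,
\[
\log\|c_{\alpha\beta}\|\le|\beta|\,\omega(z)+C(|\alpha|+|\beta|).
\]
Using $V(z)$ gives the same bound with $|\alpha|\,\omega(z)$ as the first term. Averaging the two bounds, we obtain
\[
\omega(z)\le\tfrac12\omega(z)+C.
\]
Hence $\omega_j\le2C$ on a set of measure at least $3/5$, for every $j$. The $\omega_j$ increase with $j$, so $\wh Z_z$ converges on a set of positive measure. By ergodicity it converges almost everywhere.

By \eqref{holonomic}, the functions $\zeta_\alpha$ on either disc through $z$ agree near $z$ with the Taylor coefficients of the convergent germ $\wh Z_z$. This is property (2) of Definition \ref{aa} near $z$, and recurrence extends it to the whole leaves. For property (1), let $z$ be a density point of a block on which the radius of convergence is bounded below. For almost every $p$ in this block near $z$, the point $H(z)\cap V(p)$ is typical. By property (2), $\wh Z_z$ and $\wh Z_p$ have the same germ there, so they coincide.
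\end{proof}

\begin{proof}[Proof of Theorem \ref{hull}]
By Lemma \ref{top}, $\sigma$ is $u$-analytic. The bundle $Z$ of Proposition \ref{twosided} is almost analytic by Proposition \ref{cross}. Let $\E'$ be the sum of the Oseledets subbundles other than $\E^{\rm top}$. The annihilator of $\sigma\oplus\E'$ lies in the top Oseledets subbundle of $\E^*$ over $f^{-1}$. By Lemma \ref{top} it is $s$-analytic, and so $\sigma\oplus\E'$ is $s$-analytic. Therefore $\sigma\subset Z\subset\sigma\oplus\E'$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

Let $f$ be the collision map, and suppose that the Oseledets subbundle $E\subset TX$ of some positive exponent has rank at least two. Let $E^+$ be the sum of the faster Oseledets subbundles, and let $l\ge0$ be its rank.

By amenable reduction \cite{Zi,ACO}, the cocycle on $E$ preserves either a measurable conformal structure or a measurable union of finitely many, say $m$, proper nonzero subspaces. In the first case take $m=2$; there is an invariant line in $\Sym^2E$. In the second case the powers $e^m$, with $e$ in the union, span an invariant subbundle of $\Sym^mE$. It is proper because a product of $m$ nonzero linear forms vanishes on the union. Now let
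\[
\E=\Sym^m\big(\textstyle\bigwedge^{l+1}TX\big),\qquad\text{so that}\qquad \E^{\rm top}\cong\big(\bigwedge^lE^+\big)^{\otimes m}\otimes\Sym^mE .
\]
Theorem \ref{hull} gives an almost analytic invariant subbundle $Z$ with
\[
0\ne Z\cap\E^{\rm top}\ne\E^{\rm top}.
\]
The group $GL(E)$ embeds in the symplectic group: it acts dually on the Oseledets space of the opposite exponent and trivially on the others. It preserves $\E^{\rm top}$ and acts irreducibly on it. Hence
\begin{equation}\label{notinv}
\text{for a.e.\ $z$, the fiber $Z(z)$ is not invariant under }\mathfrak{sp}(T_zX).
\end{equation}
We will contradict this.

Let $\mathcal L$ be the symplectic manifold of oriented lines in $\mathcal V$. A point $(q,v)\in\wt Q\times S^n$ determines a line, at which the tangent space of $\mathcal L$ consists of the pairs $(\delta q,\delta v)\in v^\perp\oplus v^\perp$. Outgoing lines give local symplectic coordinates on $X$, in which $f$ is the reflection in the next cylinder. We extend $Z$ along free flights to a periodic subbundle of $\Sym^m\bigwedge^{l+1}T\mathcal L$ over $\wt Q\times S^n$.

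Some pair of balls contributes an open smooth face to $\partial\wt Q$. The radii are equal, so by relabeling every pair does. The unit vectors tangent to such a face form a set with nonempty interior. We can therefore choose a component $\Omega$ of $\Omega_0$ that contains a vector tangent to a face of each pair: for $N\ge3$ take $\Omega=\Omega_0$, and for $N=2$ there is only one pair. By hypothesis $\wt Q\times\Omega$ is connected.

\begin{lem}\label{open}
Let $O\subset\wt Q\times\Omega$ be the open set of points near which $Z$ agrees almost everywhere with an analytic subbundle. Then $O$ has full measure, and $O\cap U$ is connected for every connected open set $U\subset\wt Q\times\Omega$.
\end{lem}

\begin{proof}
Let $p$ be any point on the stable or unstable manifold of a typical point $z$. Continue $\wh Z_z$ to $p$. This gives an analytic subbundle $Y$ on a ball $U$ about $p$. Let $A$ be the set of $z'\in U$ for which $\wh Z_{z'}$ is the germ of $Y$. By Definition \ref{aa}(2), $A$ is saturated and contains the typical points of the leaf near $p$. By Definition \ref{aa}(1) it has positive measure. Theorem \ref{hopf} shows that it has full measure in $U$, so $p\in O$.

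Thus $O$ contains all typical leaves. It is also invariant under free flight. So every component of $O\cap U$ is saturated, and by Theorem \ref{hopf} there is only one.
\end{proof}

From now on $Z$ denotes the analytic bundle on $O$. If $F$ is an analytic function on an open subset of $\mathcal L$, the Lie derivative along its Hamiltonian vector field induces a bundle map $\D F:Z\to\E/Z$. The operator $\D$ is of second order and has analytic coefficients. It satisfies
\begin{equation}\label{chain}
\D\big(g(F_1,F_2)\big)=\sum_i\partial_ig\;\D F_i+\sum_{i,j}\partial_i\partial_jg\;\Gamma(dF_i,dF_j),
\end{equation}
where $\Gamma$ is its symbol. Identify $\mathfrak{sp}$ with the quadratic forms on $T\mathcal L$ under the Poisson bracket. For a covector $\alpha$, we have $\Gamma(\alpha,\alpha)=0$ exactly when $\alpha^2\in\mathfrak{sp}$ preserves the fiber of $Z$.

Fix a pair $i\ne j$. Let $B_{ij}\subset\mathcal V$ be the orthogonal complement of $\{q_i=q_j\}$, which has dimension $d$, and let $P$ be the orthogonal projection onto it. The cylinders of this pair are the sets $|Pq-a|\le R$, where $R$ is a constant and $a$ runs through a lattice in $B_{ij}$. For any $a\in B_{ij}$, define functions on $\mathcal L$ by
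\[
s=|Pv|,\qquad L=|(Pq-a)\wedge Pv|,\qquad b=L/s .
\]
Thus $b$ is the impact parameter. Put $\chi=\sqrt{R^2-b^2}$ and $\psi=\arccos(b/R)$. The functions $\chi\psi$ and $\psi/\chi$ are analytic on $b>-R$, and
\[
\chi\psi=-\sqrt{b^2-R^2}\,\operatorname{arccosh}(b/R)\qquad\text{for }b>R.
\]

\begin{lem}\label{graze}
For every lattice point $a$ there is a point of $O\cap\{b=R\}$ near which
\begin{equation}\label{ident}
\chi\psi\,\D L=(R^2-b^2)\,\D s+s\,\Gamma(db,db).
\end{equation}
\end{lem}

\begin{proof}
Consider the vectors $(q,v)$, $v\in\Omega$, tangent to an open face of the cylinder. For small $t>0$, the points $(q-tv,v)$ fill a hypersurface in $\wt Q\times\Omega$, and so do the points $(q+tv,v)$. A hypersurface separates locally, so by Lemma \ref{open} the set $O$ meets each of them in a dense open set. Since $O$ is invariant under free flight, we can choose $(q,v)$ with both $(q\pm tv,v)\in O$.

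We obtain an incoming and an outgoing analytic germ at the grazing line $y_0\in\mathcal L$. They agree on nearby lines with $b>R$, since these miss the cylinder. So they are a single germ $Z$. On nearby lines with $b<R$, this germ is invariant under reflection in the cylinder.

Let $\phi_L$ and $\phi_s$ be the Hamiltonian flows of $L$ and $s$; they commute. The first rotates $Pq-a$ and $Pv$ in their common plane. The second translates $q$ at unit speed in the direction of $Pv$. The projected line cuts a chord of length $2\chi$ from the ball of radius $R$, and this chord subtends the angle $2\psi$. It follows that the reflection is $\phi_L^{-2\psi}\phi_s^{2\chi}$. This is the time one map of the Hamiltonian
\[
F=2(s\chi-L\psi),\qquad\partial_LF=-2\psi,\quad\partial_sF=2\chi .
\]

We claim that the whole flow of $F$ preserves $Z$. The map $\Psi(\theta,y)=\phi_L^{-\theta\psi/\chi}\phi_s^{\theta}(y)$ is analytic near $(0,y_0)$. The time $t$ map of $F$ is $y\mapsto\Psi(2t\chi,y)$. Its derivative, multiplied by $2\chi^2$, is
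\[
2\chi^2\,\partial_y\Psi+\theta\,\partial_\theta\Psi\otimes d(\chi^2),\qquad\theta=2t\chi.
\]
This linear map is analytic in $(\theta,y)$ near $(0,y_0)$. So the condition that it send $Z(y)$ into $Z(\Psi(\theta,y))$ is analytic. Iterating the reflection shows that the condition holds whenever $\theta=2k\chi$ with $k$ a positive integer. For fixed small $\theta>0$, the hypersurfaces $\chi^2=\theta^2/4k^2$ accumulate on $\chi^2=0$. Hence the condition holds identically, which proves the claim.

Thus $\D F=0$ on $b<R$ near $y_0$. The Hessian of $F$ in the variables $(L,s)$ is $(2s/\chi)\,db^2$. So \eqref{chain} gives \eqref{ident} on $b<R$. Both sides of \eqref{ident} are analytic across $b=R$.
\end{proof}

\begin{lem}\label{separate}
The right side of \eqref{ident} vanishes at every point of $O$, for every $a\in B_{ij}$ with $L\ne0$.
\end{lem}

\begin{proof}
At a fixed point of $O$, both $L^3\D L$ and $b^2$ times the right side of \eqref{ident} are polynomials in $a$. Call them $p_1(a)$ and $p_2(a)$. It suffices to show that $p_2$ vanishes at the lattice points off some line.

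Suppose that $d\ge3$. Then $\{L=0\}$ has codimension at least two. As $O$ is connected, \eqref{ident} holds on all of $O\setminus\{L=0\}$ for each lattice point. Fix a point of $O$ and a lattice point $a$ not parallel to $Pv$, and apply \eqref{ident} to $ka$ as $k\to\infty$. The factor $\chi\psi$ is asymptotic to $-ck\log k$, while $b$ and $L$ are asymptotic to positive multiples of $k$. This is possible only if both $p_1(ka)$ and $p_2(ka)$ vanish identically in $k$.

Suppose that $d=2$, and fix a lattice point $a$. Give $L$ and $b$ a sign by orienting $B_{ij}$ so that $b=R$ at the point found in Lemma \ref{graze}. Then \eqref{ident} holds on the component of $O\cap\{b>-R\}$ containing that point. The set $O$ is connected, and by periodicity it contains points with $b<-R$. So this component has a boundary point in $O$ at which $b=-R$. Near that point $\chi\psi-\pi\chi$ is analytic, and therefore $\chi\,\D L$ extends analytically. Since $\chi$ has a square root singularity, $\D L$ vanishes near that point, and so on all of $O$. Then the right side of \eqref{ident} vanishes on an open set, and hence on $O$.
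\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $(q,v)\in O$ such that no three of the $v_i$ are collinear and no two differences $v_i-v_j$, $v_j-v_k$ are orthogonal. Almost every point of $O$ has these properties. Let $\mathfrak h\subset\mathfrak{sp}$ be the stabilizer of the fiber of $Z$.

Let $\nu\in B_{ij}\cap v^\perp$ be a unit vector and let $\tau\in\R$. For $a=P(q+\tau v)-R\nu$ we have $b=R$, and $db$ is the covector
\[
\alpha_{\nu,\tau}(\delta q,\delta v)=\langle\nu,\delta q+\tau\,\delta v\rangle .
\]
By Lemma \ref{separate}, $\alpha_{\nu,\tau}^2\in\mathfrak h$. This holds for every pair $i\ne j$.

These covectors span the cotangent space. Indeed, the functionals $\langle\nu,\cdot\rangle$ are multiples of $w\mapsto e\cdot(w_i-w_j)$, with $e\in\R^d$ orthogonal to $v_i-v_j$. If they all vanish at $w$, then $w_i-w_j=t_{ij}(v_i-v_j)$ for all pairs. Summing around triangles shows that the $t_{ij}$ are equal, so $w\in\R v$.

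Join two of the covectors by an edge when their Poisson bracket $(\tau'-\tau)\langle\nu,\nu'\rangle$ is nonzero. The covectors of one pair form a connected subgraph. For two pairs sharing exactly one ball, $\langle\nu,\nu'\rangle$ is a nonzero multiple of $e\cdot e'$, and our choice of $v$ allows $e\cdot e'\ne0$. So the whole graph is connected.

Suppose that $\Sym^2W\subset\mathfrak h$ for a space $W$ of covectors, that $\alpha^2\in\mathfrak h$, and that $\{\alpha,\beta\}\ne0$ for some $\beta\in W$. For $\beta'\in W$ we have
\[
\{\alpha^2,\beta\beta'\}=2\{\alpha,\beta\}\,\alpha\beta'+2\{\alpha,\beta'\}\,\alpha\beta .
\]
Taking $\beta'=\beta$ gives $\alpha\beta\in\mathfrak h$, and then $\alpha\beta'\in\mathfrak h$ for all $\beta'\in W$. Thus $\Sym^2(W+\R\alpha)\subset\mathfrak h$. Adding covectors one at a time along the graph, we conclude that $\mathfrak h=\mathfrak{sp}$. This holds on a set of positive measure, contradicting \eqref{notinv}.
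\end{proof}

Corollary \ref{lorentz} is the case $N=2$, $2r=R$, since the complement of the disjoint balls of radius $R$ centered on $\Z^d$ is connected.

\end{document}
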